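\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{defi}{Definition}
\newcommand{\p}{\mathbb{P}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Necessary and sufficient conditions for the\\ invariance principle of conditioned forests.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider random forests which are uniform given their degrees. This class contains all Galton-Watson forests conditioned on their numbers of trees and of vertices. We characterize the sequences of such forests whose rescaled coding walk, height process and contour process converge jointly in law, and we describe all the limits. In particular, the invariance principle of Chaumont and Pardo extends to varying offspring distributions and general L\'evy limits, with an exact criterion. We also find the expected height of the forest up to universal constants, for every degree sequence.
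\end{abstract}

\section{Introduction}

The aim of this paper is to decide when the genealogy of a large conditioned forest has a scaling limit.

A forest with $n$ vertices may be described by its coding walk $S$, its height process $H$ or its contour process $C$. If $S$ is of order $a_n$, the natural order of $H$ and $C$ is $b_n=n/a_n$. Convergence of the walk does not force convergence of the other two processes, since it does not detect long and thin branches. For unconditioned Galton-Watson forests with offspring distributions $\mu_n$, Duquesne and Le Gall \cite{DL} showed that the missing condition is that, for each $\delta>0$, the probability of surviving $\delta b_n$ generations be $O(1/a_n)$.

For conditioned forests, the classical results concern a fixed offspring distribution. Aldous \cite{Al} and Duquesne \cite{Du} treated a single tree. Chaumont and Pardo \cite[Theorem 3]{CP} treated $k_n$ trees with $n$ vertices in total, for an aperiodic distribution attracted to a stable law of index in $(1,2]$ and $k_n/a_n\to s\in(0,\infty)$. Their limit is the stable first passage bridge together with its height process.

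Later work has dealt with the more general model of forests with prescribed degrees. Brownian limits were obtained by Broutin and Marckert \cite{BM}, Lei \cite{Le} and Marzouk \cite{Ma}. The result closest to ours is due to Blanc-Renaudie \cite{BR}. He proved Gromov-Prokhorov convergence of trees with given degrees to the inhomogeneous continuum random tree (ICRT), gave a sufficient integral condition for Gromov-Hausdorff-Prokhorov convergence, and bounded the height from above. These statements concern unordered trees; plane ICRTs are constructed in \cite{BR3}. The height process of the ICRT with parameters $(\theta_i)$ was obtained from a bridge with exchangeable increments by Aldous, Miermont and Pitman \cite{AMP} when $\sum\theta_i<\infty$. In that case Berzunza Ojeda, Holmgren and Th\'evenin \cite{BHT} derived the convergence of finitely spanned subtrees from that of the walk, and they mention the definition of the height process for $\sum\theta_i=\infty$ as an open problem. For $\theta_0=0$, Wang \cite{Wa} recovered the spanned subtrees from the jumps of the bridge.

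We prove that, for any forests which are uniform given their possibly random degrees, and any scales $a_n,b_n\to\infty$, the height process is tight \emph{if and only if} the empirical offspring distribution satisfies the condition of Duquesne and Le Gall (Theorem \ref{tight}). No assumption is made on the number of trees or on the walk. The same condition characterizes Gromov-Hausdorff tightness, and it is strictly weaker than the condition of \cite{BR}. Our main result, Theorem \ref{main}, then characterizes the convergence of $(S,H,C)$ and expresses the limiting height process as a functional of the limiting walk. Theorem \ref{gw} translates this into a criterion on $\mu_n$ for conditioned Galton-Watson forests. This translation requires a local hypothesis, and we show that it is false without one. Along the way, we prove that the height is always of order $\min_j(j+nq(j))$, where $q(j)$ is the probability that the branching process with the empirical offspring distribution survives $j$ generations (Theorem \ref{height}).

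The method is to erase all the leaves repeatedly, as in \cite{Ne,EPW}, and to record the erasure with a code of Pr\"ufer type. Codes which remove the leaves in rounds go back to Neville \cite{Nv} and Deo and Micikevicius \cite{DM}. The related code of Foata and Fuchs \cite{FF} is the basis of \cite{BR} and \cite{AD}. The point here is that the sizes of the erased forests are the iterates of a single random monotone function, which is close to the generating function map of the branching process.

Section 2 presents the code and Section 3 applies it to the height. Section 4 constructs the limiting first passage bridges. The invariance principles are stated and proved in Section 5.

\section{Discrete forests and their erasure.}

A forest is a finite sequence of finite rooted ordered trees. The degree of a vertex is its number of children. Let $\F$ have $k$ trees and $n$ vertices, listed in lexicographical order as $u(0),\dots,u(n-1)$. The coding walk starts at $S_0=0$, and $S_{i+1}-S_i+1$ is the degree of $u(i)$. We write $H_i$ for the generation of $u(i)$, with $H_n=0$, and $\Gamma=1+\max_iH_i$. The contour process $(C_t,\,0\le t\le2n)$ is defined as in \cite{CP} and \cite[Section 2.4]{DL}. It satisfies
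\begin{equation}\label{ch}
|C_t-H_i|\le|H_{i+1}-H_i|+1,\qquad 2i-H_i\le t\le 2(i+1)-H_{i+1}.
\end{equation}

A degree sequence is a vector $\mathbf d=(d_1,\dots,d_n)\in\mathbb Z_+^n$ with $k=n-\sum d_i\ge1$. It has $n$ \emph{slots}: the root slots $(0,l)$, $1\le l\le k$, and the slots $(i,l)$, $1\le l\le d_i$, which are \emph{owned} by $i\in\{1,\dots,n\}$. A labelled forest with degrees $\mathbf d$ is a bijection from $\{1,\dots,n\}$ to the slots which creates no cycle. The vertex placed in $(i,l)$ is the $l$-th child of $i$, or the $l$-th root if $i=0$.

\begin{defi}
A random forest with $n$ vertices is degree-uniform if it is obtained by drawing a possibly random degree sequence $\mathbf d$, and then a uniform labelled forest with degrees $\mathbf d$. Its empirical distribution is $\hat\mu=\frac1n\sum_i\delta_{d_i}$.
\end{defi}

A \emph{word} is an ordering $w=(w_1,\dots,w_n)$ of the slots such that $w_1$ is a root slot. Let $R(m)$ be the number of vertices which own at least one of $w_1,\dots,w_m$, and put $D(m)=m-R(m)$. We extend $R$ and $D$ to $[0,n]$ by linear interpolation. Both are nondecreasing and $1$-Lipschitz, and $D\ge1$ on $[1,n]$.

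Dismantle a labelled forest by removing one leaf at a time. Call the removed vertices $v_n,v_{n-1},\dots,v_1$, and let $w_m$ be the slot occupied by $v_m$. When $m$ vertices remain, the leaves are the remaining vertices all of whose slots are among $w_{m+1},\dots,w_n$. A \emph{rule} chooses $v_m$ among them, as a function of $(v_l,w_l)_{l>m}$.

\begin{lemma}\label{code}
For every rule, this defines a bijection between labelled forests with degrees $\mathbf d$ and words. When $m$ vertices remain, there are $D(m)$ leaves.
\end{lemma}

\begin{proof}
The last vertex removed is a root, so $w$ is a word. Conversely, take any word and suppose that $v_n,\dots,v_{m+1}$ have been chosen by the rule. None of them owns a slot among $w_1,\dots,w_m$. So exactly $m-R(m)\ge1$ of the remaining vertices own none of these slots, and the rule determines $v_m$. Place each $v_m$ in $w_m$. The owner of $w_m$, if there is one, is some $v_l$ with $l<m$, so there is no cycle. This is the unique forest with code $w$.
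\end{proof}

In particular there are $k(n-1)!$ labelled forests for each $\mathbf d$. Let $\F^{k,n}_\mu$ be a Galton-Watson forest with $k$ trees and offspring distribution $\mu$, conditioned to have $n$ vertices. After a uniform labelling, the probability of a forest is proportional to $\prod\mu(d_i)$. Hence $\F^{k,n}_\mu$ is degree-uniform, and $\mathbf d$ has the law of an i.i.d.\ sample $(\xi_1,\dots,\xi_n)$ of $\mu$ given $W_n=-k$, where $W_m=\sum_{i\le m}(\xi_i-1)$. We always assume that $\p(W_n=-k)>0$.

Let $N_j(\F)$ be the number of vertices having a descendant at distance $j$. These are the vertices left after erasing all the leaves $j$ times, so $\Gamma=\min\{j:N_j(\F)=0\}$. If $P$ is a set of leaves, $\F^P$ denotes the forest formed by $P$ and its ancestors. We write $R^j$ for the $j$-th iterate of $R$ and we set
\[M_p=\max\{m\le n:D(m)\le p\}.\]

\begin{proposition}\label{erase}
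Let $\F$ be uniform with degrees $\mathbf d$, let $w$ be a uniform word, and fix a set $P$ of $p\ge1$ labels of degree $0$.
\begin{itemize}
\item[$(1)$] $(N_j(\F^P))_{j\ge0}$ has the law of $(R^j(M_p))_{j\ge0}$. In particular, $(N_j(\F))_{j\ge0}$ has the law of $(R^j(n))_{j\ge0}$.
\item[$(2)$] If $p=1$, the sequence of slots occupied by the vertices of $\F^P$, from the root to the leaf, has the law of $(w_1,\dots,w_{M_1})$.
\end{itemize}
\end{proposition}

\begin{proof}
Use the following rule. As long as there is a leaf outside $P$, remove the smallest such leaf. This phase ends with the forest $\F^P$, which has $M_p$ vertices by Lemma \ref{code}. Then proceed in rounds: list the current leaves and remove them in increasing order. A round which starts with $m$ vertices ends with $m-D(m)=R(m)$ vertices. Both assertions follow.
\end{proof}

\section{The height of a conditioned forest}

Let $\mu$ be an offspring distribution with mean at most $1$ and generating function $f$. Let $q_\mu(j)$ be the probability that generation $j$ of a $\mu$-Galton-Watson tree is not empty. For $x\in[0,n]$, set
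\[G(x)=n\big(1-f(1-x/n)\big),\qquad\Phi(x)=x-G(x),\qquad x_j=G^j(n)=nq_\mu(j).\]
The derivative $G'$ is nonincreasing and convex, with values in $[0,1]$. So $G$ is concave, $\Phi$ is convex, $\Phi'$ is concave, and $G$ and $\Phi$ are nondecreasing and $1$-Lipschitz. It follows that
\begin{equation}\label{doubling}
\lambda^2\Phi(x)\le\Phi(\lambda x)\le\lambda\Phi(x),\qquad0\le\lambda\le1.
\end{equation}
We also have
\begin{equation}\label{min}
G(x)\wedge\Phi(x)\le4\Phi(G(x)).
\end{equation}
Indeed, put $y=G(x)$. If $x\le2y$, then $\Phi(x)\le4\Phi(y)$. Otherwise $4\Phi(y)\ge\Phi(2y)\ge2y-G(x)=y$.

When $\mu=\hat\mu$, we have $\Phi(nq)=kq+q\sum_i\sum_{0\le r<d_i}(1-(1-q)^r)$ for $q\in[0,1]$. The summand is concave in $r$ and at most $rq\wedge1$. With $y_i=(d_i-1)^+q$, this gives
\begin{equation}\label{phi}
kq+\frac14\sum_i(y_i\wedge y_i^2)\le\Phi(nq)\le kq+q\sum_i\sum_{r<d_i}(rq\wedge1).
\end{equation}
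Put $\sigma^2=\sum_id_i(d_i-1)$. If $Y^2=\sum y_i^2$, then $Y^2\ge\sigma^2q^2/2$ and $\sum(y_i\wedge y_i^2)\ge Y\wedge Y^2$. Therefore
\begin{equation}\label{phisigma}
kq+\tfrac18(\sigma q\wedge\sigma^2q^2)\le\Phi(nq)\le kq+\tfrac12\sigma^2q^2.
\end{equation}

Given a degree-uniform forest, let $w$ be a uniform word conditionally on $\mathbf d$. We say that the forest is \emph{$A$-close to $\mu$} if
\begin{equation}\label{close}
\e\big[(R(x)-G(x))^2\big]\le A\big(1+\Phi(G(x))\big),\qquad x\in[0,n].
\end{equation}

\begin{lemma}\label{var}
$(1)$ There is a universal $A$ such that every uniform forest with deterministic degrees is $A$-close to $\hat\mu$.

\noindent$(2)$ Suppose that
\begin{equation}
\max_i\p(W_{\fl{n/2}}=i)\le A_0\,\p(W_n=-k).\tag{M}
\end{equation}
Then $\F^{k,n}_\mu$ is $A$-close to $\mu$, with $A$ depending only on $A_0$.
\end{lemma}

\begin{proof}
(1) By \eqref{min}, it is enough to find a universal $A_1$ such that
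\begin{equation}\label{close2}
\e\big[(R(x)-G(x))^2\big]\le A_1\big(1+G(x)\wedge\Phi(x)\big).
\end{equation}
By the Lipschitz property we may take $x=m\in\{1,\dots,n-1\}$. Let $E$ be a uniform set of $m$ slots, $R(E)$ its number of owners, and $r(m)=\e R(E)$. If $w_1\notin E$, replace a uniform element of $E$ by $w_1$. The resulting set has the law of $\{w_1,\dots,w_m\}$, so we may assume that $|R(m)-R(E)|\le1$.

Let $E'$ be obtained by exchanging a uniform element of $E$ with a uniform element of its complement. This is the Bernoulli-Laplace chain, whose spectral gap is $n/(m(n-m))$, see \cite{DS}. Since $|R(E')-R(E)|\le1$, the Poincar\'e inequality and reversibility give
\[\Var R(E)\le m\,\p(R(E')<R(E))=m\,\p(R(E')>R(E)).\]
A decrease requires that the removed slot be the only slot of its owner in $E$, and there are at most $R(E)$ such slots. An increase requires that it be a root slot or share its owner with another element of $E$, and there are at most $2(m-R(E))$ such slots. Hence $\Var R(E)\le2\,(r(m)\wedge(m-r(m)))$.

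It remains to check that $|r(m)-G(m)|\le1$. The increments
\[\rho(l)=r(l+1)-r(l)=\frac1n\sum_id_i\prod_{t=1}^{d_i-1}\Big(1-\frac l{n-t}\Big)^+\]
are nonincreasing and convex in $l$, with values in $[0,1]$. So $|\rho(l)-\rho(m)|\le|l-m|/m$, and
\[|r(l)-r(m)-(l-m)\rho(m)|\le(l-m)^2/m.\]
Take $l$ binomial with parameters $n$ and $m/n$. Then $r(l)$ has mean $G(m)$, and the right-hand side has mean at most $1$. This proves \eqref{close2}.

(2) Put $q=x/n$ and $\hat G(x)=\sum_i(1-(1-q)^{d_i})$. The variable $\zeta=1-(1-q)^{\xi_1}$ lies in $[0,1]$ and has mean $G(x)/n$, so $n\Var\zeta\le G(x)$. Since $f(1-q)=1-q+\Phi(nq)/n$, we also have
\[n\Var\zeta=n\big(f((1-q)^2)-f(1-q)^2\big)\le\Phi(n(2q-q^2))\le4\Phi(x).\]
The quantity $\max_i\p(W_m=i)$ is nonincreasing in $m$. So by (M), each of the two halves of $\mathbf d$ has density at most $A_0$ with respect to an i.i.d.\ sample. Consequently
\[\e[(\hat G(x)-G(x))^2]\le8A_0\,(G(x)\wedge\Phi(x)).\]
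By \eqref{close2} applied given $\mathbf d$,
\[\e[(R(x)-\hat G(x))^2]\le A_1\big(1+G(x)\wedge\Phi(x)+\e|\hat G(x)-G(x)|\big).\]
We conclude with \eqref{min}.
\end{proof}

In the rest of this section we assume \eqref{close}. The letter $A'$ denotes a constant which depends only on $A$ and may change from line to line.

\begin{theorem}\label{height}
Let the forest be $A$-close to $\mu$, and put $h=\min_{j\ge0}(j+nq_\mu(j))$.
\begin{itemize}
\item[$(1)$] We have $\e\Gamma\le A'h$, and $\p(\Gamma\le\eps h)\le A'\sqrt\eps$ for all $\eps>0$. In particular, for every degree sequence and $\mu=\hat\mu$, the ratio $\e\Gamma/h$ lies between two universal positive constants.
\item[$(2)$] Along any sequence of forests and distributions for which $A$ is fixed and $\Phi(h)\to\infty$, we have $\Gamma/h\to1$ in probability.
\end{itemize}
\end{theorem}

For $\mu=\hat\mu$, the condition in (2) means that $h(k+\sigma)/n\to\infty$, by \eqref{phisigma}. Laws of large numbers for the height were known for particular families of trees, see for instance \cite{Ko,ADK}.

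By Proposition \ref{erase}, we may work with $N_j=R^j(n)$. Let $V_l$ be the number of indices $i$ such that $x_{l+1}<N_i\le x_l$, and set
\[Q_l=\frac{|R(x_l)-x_{l+1}|}{1\vee D(x_{l+1})}.\]

\begin{lemma}\label{compare}
We have $V_l\le2+Q_l$ and $\e Q_l\le A'$. For all integers $j,\lambda\ge1$,
\begin{equation}\label{two}
\p(N_{\lambda j}>x_j)\le A'/\lambda,\qquad\p(N_j<x_{3j}/2)\le A'\sqrt{j/x_{3j}}.
\end{equation}
\end{lemma}

\begin{proof}
Since $D-\Phi=G-R$, the bound \eqref{close} and Chebyshev's inequality give
\begin{equation}\label{cheb}
\e D(x)\le A'(1+\Phi(x)),\qquad\p\big(D(x)<\Phi(x)/2\big)\le\frac{A'}{1+\Phi(x)}.
\end{equation}
In particular $\e[(1\vee D(x))^{-2}]\le A'/(1+\Phi(x))$. Together with \eqref{close} and the Cauchy-Schwarz inequality, this yields $\e Q_l\le A'$.

One step after its first visit to $(x_{l+1},x_l]$, the sequence $(N_i)$ is at most $R(x_l)$. Each visit is followed by a decrease of at least $1\vee D(x_{l+1})$. Hence $V_l\le2+Q_l$. If $N_{\lambda j}>x_j$, then $\sum_{l<j}V_l>\lambda j$, so the first bound in \eqref{two} is Markov's inequality.

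For the second bound, we may assume that $K=x_{3j}/j\ge1$. If $\Phi(x_{3j})\le\sqrt K$, it follows from $N_j\ge R^j(x_{3j})\ge x_{3j}-jD(x_{3j})$ and \eqref{cheb}. Otherwise, call $l<3j$ bad if $R(x_l)<x_{l+2}$. Since $x_{l+2}=x_{l+1}-\Phi(x_{l+1})$, each $l$ is bad with probability at most $2A/\sqrt K$. Suppose that $N_j<x_{3j}$. For each $l<3j$ there is then an $i<j$ with $N_{i+1}<x_l\le N_i$. If $l$ is not bad, we get $x_{l+2}\le N_{i+1}<x_l$, which holds for at most two values of $l$ for each $i$. So at least $j$ indices are bad, an event of probability at most $6A/\sqrt K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{height}]
(1) The integers $N_i$ decrease strictly until they vanish, so $\Gamma\le\sum_{l<j}V_l+x_j$ for all $j$. This gives the upper bound. For the lower bound we may assume that $\eps\le1/6$ and $j=\fl{\eps h}\ge1$. Then $x_{3j}\ge h-3j\ge h/2$, and \eqref{two} bounds $\p(N_j=0)$ as required.

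(2) Fix $\eps\in(0,1)$ and an integer $K\ge2$. Let $J$ be the last index with $x_J\ge\eps h$. By \eqref{doubling}, $\Phi(x_J)\to\infty$. Thus $l+x_l$ eventually decreases on $\{0,\dots,J+1\}$, and $(1-\eps)h-1\le J\le h$. Note also that $h\ge\Phi(h)\to\infty$.

For $l\le J$, put $\phi_l=\Phi(x_l)/x_l$. This sequence is nonincreasing, and $\phi_{l+1}\ge\phi_l/4$ by \eqref{min}. For $l+K\le J$ and $0\le i\le K$, put $y_i^\pm=x_{l+i}(1\pm i\phi_{l+K}/K)$. Then $y_0^\pm=x_l$, $y_K^-=x_{l+K+1}$, and $y_i^+\le x_{l+i-1}$ for $i\ge1$. For $i<K$, the concavity of $G$ and \eqref{doubling} give
\[\pm\big(y_{i+1}^\pm-G(y_i^\pm)\big)\ge\frac{x_{l+i+1}\phi_{l+K}}K\ge\frac{\Phi(x_{l+i+1})}{K4^K},\qquad\Phi(G(y_i^\pm))\le4\Phi(x_{l+i+1}).\]
By \eqref{close}, with probability tending to $1$ uniformly in $l$, we have $R(y_i^+)\le y_{i+1}^+$ and $R(y_i^-)\ge y_{i+1}^-$ for all $i<K$. In that case
\begin{equation}\label{regular}
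x_{l+K+1}\le R^K(x_l)\le x_{l+K-1}.
\end{equation}
So the number $J'$ of indices $l\le J-K$ for which \eqref{regular} fails satisfies $J'/J\to0$ in probability.

When \eqref{regular} holds, monotonicity of $R$ shows that $(N_i)$ visits $(x_{l+K-1},x_l]$ at most $K$ times and $[x_{l+K+1},x_l)$ at least $K$ times. Let $l$ run through the multiples of $K-1$ for the upper bound, and through the multiples of $K+1$ below $J-K$ for the lower bound. We obtain
\[K\Big(\frac J{K+1}-1-J'\Big)\le\Gamma\le\frac{KJ}{K-1}+2K(1+J')+\sum_{l\le J}Q_l+\eps h.\]
Now apply \eqref{cheb} at the points $2^ix_J\le n$, $i\ge0$, and use \eqref{doubling}. With probability $1-O(1/\Phi(x_J))$, we have $D\ge\Phi/8$ on $[x_J,n]$. On this event and for $l<J$, $Q_l$ is at most $8|R(x_l)-x_{l+1}|/\Phi(x_{l+1})$, whose mean is $O(\Phi(x_J)^{-1/2})$. As $\e Q_J\le A'$, we get $J^{-1}\sum_{l\le J}Q_l\to0$ in probability. It remains to let $K\to\infty$ and $\eps\to0$.
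\end{proof}

\section{Construction of the limiting first passage bridges}

From now on, $\F_n$ is a degree-uniform forest with $n$ vertices and $k_n$ trees, where $n$ runs through any infinite set of integers. We fix scales
\[a_n\to\infty,\qquad b_n=n/a_n\to\infty,\]
and we define three elements of the Skorokhod space $\mathbb D=\mathbb D([0,1])$ by
\[X^n_t=S_{\fl{nt}}/a_n,\qquad\bar H^n_t=H_{\fl{nt}}/b_n,\qquad C^n_t=C_{2nt}/b_n.\]
Let $\kappa_n=a_n^{-2}\sum_i(d_i-1)^2\delta_{(d_i-1)/a_n}$. This measure has total mass $(\sigma_n^2+k_n)/a_n^2$. Our two conditions are the following.
\begin{itemize}
\item[(H1)] $(k_n/a_n,\kappa_n)$ converges in law to a pair $(s,\kappa)$, where $s\in[0,\infty)$ and finite measures on $\mathbb R$ carry the weak topology.
\item[(H2)] For every $\delta>0$, the sequence $a_n\,q_{\hat\mu_n}(\fl{\delta b_n})$ is tight.
\end{itemize}
For deterministic degrees, (H2) says that $x_{\fl{\delta b_n}}=O(b_n)$. In (H1), the limit has the form $\kappa=\theta_0^2\delta_0+\sum_{i\ge1}\theta_i^2\delta_{\theta_i}$, with $\theta_i\ge0$. We associate with it
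\[\psi(\lambda)=\frac{\theta_0^2\lambda^2}2+\sum_{i\ge1}(e^{-\lambda\theta_i}-1+\lambda\theta_i),\qquad c_\eps=\frac{\theta_0^2}2+\sum_{i\ge1}\chi_\eps(\theta_i),\]
where $\chi_\eps(x)=\int_0^x(y\wedge\eps)\,dy$. Note that $\psi(\lambda)\le\lambda^2c_{1/\lambda}\le2\psi(\lambda)$. For deterministic degrees, (H1) implies that
\begin{equation}\label{cn}
c^n_\eps:=\frac1{a_n}\sum_i\sum_{r<d_i}\Big(\frac r{a_n}\wedge\eps\Big)=\frac{\sigma_n^2}{2a_n^2}-\frac1{a_n}\sum_i\sum_{r<d_i}\Big(\frac r{a_n}-\eps\Big)^+\longrightarrow c_\eps,
\end{equation}
since only boundedly many $i$ contribute to the last sum.

\begin{proposition}\label{grey}
A deterministic pair $(s,\kappa)$ of the above form is the limit of deterministic degree sequences satisfying {\rm(H1)} and {\rm(H2)}, for some scales, if and only if
\begin{equation}\label{cond}
\int_1^\infty\frac{d\lambda}{\psi(\lambda)}<\infty.
\end{equation}
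In this case $c_\eps/\eps\to\infty$ as $\eps\to0$, and $\theta_0>0$ or $\sum\theta_i=\infty$.
\end{proposition}

\begin{proof}
Assume (H1) and (H2). By \eqref{phi} and \eqref{cn},
\[\limsup_n\Phi(\lambda b_n)\le\tilde\psi(\lambda):=s\lambda+2\psi(\lambda).\]
Choose $l_0$ such that $x_{\fl{b_n}}\le2^{l_0}b_n$ for all $n$, and fix $L>l_0$. For large $n$, the orbit of $2^Lb_n$ under $G$ enters $[0,2^{l_0}b_n]$ within $b_n$ steps. Its steps are bounded, and those starting in $(2^{l-1}b_n,2^lb_n]$ have length at most $\tilde\psi(2^l)+o(1)$. Hence $\sum_{l_0<l\le L}2^{l-1}/\tilde\psi(2^l)\le1$, and $1/\tilde\psi$ is integrable at infinity. By convexity $\tilde\psi(\lambda)/\lambda\to\infty$, so $\tilde\psi\sim2\psi$. This gives \eqref{cond} and the last assertions.

Conversely, assume \eqref{cond}. Take $a_n=n^{1/3}$ and $k_n=\fl{sa_n}+1$. For each $i\ge1$ with $a_n\theta_i\ge1$, take a vertex of degree $\fl{a_n\theta_i}+1$. Add
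\[m_n=\Big\lceil\frac{a_n^2}2\Big(\theta_0^2+\sum_{i\ge1,\,a_n\theta_i<1}\theta_i^2\Big)\Big\rceil\]
vertices of degree $2$, and $k_n+m_n+\sum_{i\ge1}\fl{a_n\theta_i}$ leaves. The last sum is $o(a_n^2)$ by dominated convergence, so we have used $O(a_n^2)$ vertices. Give degree $1$ to all the others. Then (H1) holds, and \eqref{phi} gives $\Phi(\lambda b_n)\ge\psi(\lambda)/16$ for $\lambda\le a_n$. Since $\int_{x_{l+1}}^{x_l}dx/\Phi(x)\ge1$ for every $l$, we get $j\le16\,b_n\int_{x_j/b_n}^\infty d\lambda/\psi(\lambda)$, and (H2) follows.
\end{proof}

Let $B^n$ be the path obtained by permuting the $n$ increments of $X^n$ uniformly at random. Kallenberg's theorem \cite[Theorem 16.23]{Ka} states that $B^n$ converges in law in $\mathbb D$ if and only if (H1) holds. The limit is then
\[B_t=-st+\theta_0\gamma_t+\sum_{i\ge1}\theta_i(\ind_{\{U_i\le t\}}-t),\]
where $\gamma$ is a Brownian bridge and $U_0,U_1,\dots$ are uniform on $[0,1]$, all of them independent and independent of $(s,\kappa)$. The \emph{shift} of a path $x$ at time $T$ is $(x_{T+t}-x_T,\,0\le t\le1)$, with the convention $x_{1+t}=x_1+x_t$.

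\begin{defi}
Suppose that \eqref{cond} holds a.s. The first passage bridge $X^{br}$ with parameters $(s,\kappa)$ is the shift of $B$ at $T=\inf\{t:B_t\le\inf B+sU_0\}$.
\end{defi}

This transformation comes from \cite{BCP}; for $s=0$ it is the Vervaat transform. Its discrete form is the cycle lemma. Namely, $X^n$ has the law of the shift of $B^n$ at its first hitting time of $\min B^n+\fl{k_nU_0}/a_n$, and $B^n$ has the law of the shift of $X^n$ at an independent uniform point of $\{1/n,\dots,1\}$.

\begin{lemma}\label{walk}
If $X^n$ converges in law, then {\rm(H1)} holds. If the degrees are deterministic and satisfy {\rm(H1)} and {\rm(H2)}, then $X^n\Rightarrow X^{br}$.
\end{lemma}

\begin{proof}
The shift is continuous at every pair $(x,T)$ such that $T\in(0,1)$ is a continuity point of $x$. So the convergence of $X^n$ implies that of $B^n$, hence (H1).

For the second assertion, we need that $T$ is a.s.\ such a point for $B$, and that the hitting time is a.s.\ a continuous functional. If $s>0$, the running infimum of $B$ is continuous. It a.s.\ takes the value $\inf B+sU_0\in(\inf B,0)$ at a single time, which is not a jump time, because only countably many levels are exceptional. If $s=0$, we use that $\theta_0>0$ or $\sum\theta_i=\infty$. Under this condition, $B$ a.s.\ reaches its infimum at a unique time \cite{Kn} and is continuous there \cite[Theorem 2]{AU}. Both cases give what is needed.
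\end{proof}

For $x\in\mathbb D$ and $\eps>0$, define
\[Z^\eps_t(x)=x_t-\inf_{[0,t]}x-\sum_{0<u\le t}\Big(\inf_{[u,t]}x-x_{u-}-\eps\Big)^+.\]
Only the finitely many jumps larger than $\eps$ contribute to the sum. Hence $(x,t)\mapsto Z_t^\eps(x)$ is continuous at every pair such that $x$ is continuous at $t$.

In a discrete forest, for $l<i$, the quantity $\min_{[l+1,i]}S-S_l$ is nonnegative exactly when $u(l)$ is an ancestor of $u(i)$. It is then the number $r_l$ of children of $u(l)$ to the right of the ancestral line of $u(i)$. These numbers add up to $S_i-\min_{[0,i]}S$. Therefore
\begin{equation}\label{Zdisc}
Z^\eps_{i/n}(X^n)=\sum_{l<i,\ u(l)\text{ ancestor of }u(i)}\Big(\frac{r_l}{a_n}\wedge\eps\Big).
\end{equation}

\section{Invariance principles}

Let $\mathcal T^n$ be the real tree coded by $C^n$. It is the forest $\F_n$ with its roots identified and with edges of length $1/b_n$.

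\begin{theorem}\label{tight}
For any degree-uniform forests $\F_n$, the following are equivalent:
\begin{itemize}
\item[$(1)$] condition {\rm(H2)} holds;
\item[$(2)$] $(\bar H^n)$ is tight in $\mathbb D$;
\item[$(3)$] $(C^n)$ is tight in $\mathbb D$;
\item[$(4)$] $(\mathcal T^n)$ is tight for the Gromov-Hausdorff topology.
\end{itemize}
In this case all limit points of $\bar H^n$ are continuous, and $\|\bar H^n-C^n\|_\infty\to0$ in probability.
\end{theorem}

\begin{theorem}\label{main}
For any degree-uniform forests $\F_n$, the triple $(X^n,\bar H^n,C^n)$ converges in law if and only if {\rm(H1)} and {\rm(H2)} hold. In this case \eqref{cond} holds a.s., and
\[(X^n,\bar H^n,C^n)\Longrightarrow(X^{br},\bar H^{br},\bar H^{br}),\]
where $\bar H^{br}$ is the unique continuous process such that
\begin{equation}\label{Hdef}
\bar H^{br}_t=\lim_{\eps\to0}\frac{Z^\eps_t(X^{br})}{c_\eps}\qquad\text{in measure for }\p\otimes dt.
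\end{equation}
Every deterministic pair $(s,\kappa)$ which satisfies \eqref{cond} occurs.
\end{theorem}

\begin{corollary}
Under {\rm(H1)} and {\rm(H2)}, $\mathcal T^n$ converges in law, for the Gromov-Hausdorff topology, to the tree coded by $\bar H^{br}$. If $s=0$ and $\kappa$ is deterministic with mass $1$, this tree is the ICRT with parameters $(\theta_i)_{i\ge0}$.
\end{corollary}

\begin{proof}
The tree coded by a continuous function is a $2$-Lipschitz function of it for the uniform norm \cite[Lemma 2.3]{DL2}. Distances between uniformly sampled points also converge. For the trees built in Proposition \ref{grey}, the Gromov-Prokhorov limit is the ICRT by \cite[Theorem 1.1]{BR}.
\end{proof}

The ICRT is compact exactly under \eqref{cond}, see \cite{BR2}. So \eqref{Hdef} constructs a continuous height process for every compact ICRT.

We now return to Galton-Watson forests. Let $\mu_n$ have mean at most $1$, let $W$ be the associated walk, and let $g_n$ be the greatest common divisor of the support of $\mu_n$. The local limit hypothesis reads as follows.
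\begin{itemize}
\item[(L)] $(W_{\fl{nt}}/a_n)_{t\ge0}$ converges in law to a L\'evy process $X$ of infinite variation, which does not drift to $+\infty$ and has bounded continuous densities $p_t$. Moreover, whenever $m/n\to t\in(0,1]$,
\[\sup_{i\in g_n\mathbb Z-m}\Big|\frac{a_n}{g_n}\p(W_m=i)-p_t(i/a_n)\Big|\to0.\]
\end{itemize}

\begin{theorem}\label{gw}
Let $\F_n=\F^{k_n,n}_{\mu_n}$.
\begin{itemize}
\item[$(1)$] Suppose that {\rm(M)} holds with $A_0$ independent of $n$. Then each assertion of Theorem $\ref{tight}$ is equivalent to
\begin{equation}\label{DL}
\sup_na_n\,q_{\mu_n}(\fl{\delta b_n})<\infty\qquad\text{for all }\delta>0.
\end{equation}
\item[$(2)$] Suppose that {\rm(L)} holds and that $k_n/a_n\to s\in[0,\infty)$, with $p_1(-s)>0$. Then $(X^n,\bar H^n,C^n)$ converges in law if and only if \eqref{DL} holds. In this case $X^{br}$ is the first passage bridge of $X$ from $0$ to $-s$ with length $1$, or its normalized excursion if $s=0$, and
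\begin{equation}\label{LL}
\bar H^{br}_t=\lim_{\eps\to0}\frac1\eps\int_0^t\ind_{\{X^{br}_u-\inf_{[u,t]}X^{br}<\eps\}}\,du\qquad\text{in measure for }\p\otimes dt.
\end{equation}
\end{itemize}
\end{theorem}

Here the normalized excursion is the Vervaat transform of the bridge of $X$, as in \cite{KM}, and \eqref{LL} is the usual definition of the height process. Let $\mu_n=\mu$ be critical and attracted to a stable law of index in $(1,2]$. Then (L) is Gnedenko's local limit theorem, and \eqref{DL} holds by \cite[Theorem 2.3.2]{DL}. So Theorem \ref{gw} contains the invariance principles of \cite{CP} and \cite{Du}.

The proofs rest on three lemmas. The first one expresses (H2) in terms of erasure. The second shows that the forest is close to the part spanned by finitely many leaves, which is the criterion of Aldous \cite{Al}. The third describes a single ancestral line. Throughout, $\ell=\fl{\delta b_n}$.

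\begin{lemma}\label{T}
Condition {\rm(H2)} is equivalent to
\begin{equation}\label{Ntight}
N_{\fl{\delta b_n}}(\F_n)/b_n\ \text{ is tight for every }\delta>0.
\end{equation}
In the setting of Theorem $\ref{gw}\,(1)$, condition \eqref{Ntight} is also equivalent to \eqref{DL}.
\end{lemma}

\begin{proof}
Apply \eqref{two} conditionally on the degrees, with $\mu=\hat\mu_n$. The first bound, with $j=\fl{\delta b_n/\lambda}$, gives
\[\p(N_\ell>Kb_n)\le\p(x_j>Kb_n)+A'/\lambda.\]
The second bound, with $j=\fl{\delta b_n/3}$, gives
\[\p(x_\ell>Kj)\le\p(N_j>Kj/2)+A'/\sqrt K.\]
This proves the first equivalence. By Lemma \ref{var} (2), the same inequalities hold with $\mu=\mu_n$ under (M), which proves the second one.
\end{proof}

Let $P$ consist of the $p$ smallest labels of degree $0$, or of all of them if there are fewer than $p$. Let $\mathcal E_p$ be the event that some vertex of $\F_n$ has an ancestor at distance $2\ell$ which is not in $\F_n^P$.

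\begin{lemma}\label{leaf}
For deterministic degrees satisfying {\rm(H2)}, and for every $\delta>0$,
\[\lim_{p\to\infty}\limsup_n\p(\mathcal E_p)=0.\]
\end{lemma}

\begin{proof}
We always have $N_\ell(\F_n^P)\le N_\ell(\F_n)$. On $\mathcal E_p$ the difference is at least $\ell$, because the ancestors at distances $\ell,\dots,2\ell$ of the vertex in question lie outside $\F_n^P$. Apply Proposition \ref{erase} separately to $\F_n$ and to $\F_n^P$. For $K>0$, we get
\begin{align*}
\ell\,\p\big(\mathcal E_p,\,N_\ell(\F_n)\le Kb_n\big)&\le\e[N_\ell(\F_n)\wedge Kb_n]-\e[N_\ell(\F_n^P)\wedge Kb_n]\\
&=\e\big[R^\ell(n)\wedge Kb_n-R^\ell(M_p)\wedge Kb_n\big].
\end{align*}
The last line involves a single word. Write $N_j=R^j(n)$ and $L_j=D(N_j)=N_j-N_{j+1}$. The sequence $(L_j)$ is nonincreasing, so $L_j\le2N_{\fl{j/2}}/j$. By \eqref{Ntight}, $L_{\fl{\delta'b_n}}$ is tight for every $\delta'>0$.

Take $j=\fl{\delta'b_n}$. If $L_j\le p$, then $N_j\le M_p$, and so $R^\ell(M_p)\ge N_{\ell+j}\ge N_\ell-jL_\ell$. Thus, for $K'>0$,
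\[\p(\mathcal E_p)\le\p(N_\ell>Kb_n)+\frac{Kb_n}\ell\big(\p(L_\ell>K')+\p(L_j>p)\big)+\frac{jK'}\ell.\]
Choose successively $K$ large, $K'$ large, $\delta'$ small and $p$ large.
\end{proof}

Let $u_0,\dots,u_\ell$ be a path in which each vertex is a child of the previous one. We say that it \emph{carries on its right} the younger siblings of $u_1,\dots,u_\ell$ and all their descendants. The left side is defined with older siblings. The next proof is a law of large numbers along an ancestral line, in the spirit of \cite{MM,BM}.

\begin{lemma}\label{spine}
Suppose that the degrees are deterministic and satisfy {\rm(H1)} and {\rm(H2)}. Let $u(I)$ be the leaf with a given label.
\begin{itemize}
\item[$(1)$] For every $\eta>0$, $\ \lim_{\eps\to0}\limsup_n\p\big(|\bar H^n_{I/n}-Z^\eps_{I/n}(X^n)/c_\eps|>\eta\big)=0$.
\item[$(2)$] Let $\mathcal A_\eta$ be the event that every path of $\ell$ edges in the ancestral line of $u(I)$ carries more than $\eta n$ vertices on each side. For every $\delta>0$, $\ \lim_{\eta\to0}\liminf_n\p(\mathcal A_\eta)=1$.
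\end{itemize}
\end{lemma}

\begin{proof}
Give the weight $((d_i-l)/a_n)\wedge\eps$ to the slot $(i,l)$ for $i\ge1$, and the weight $0$ to root slots. The total weight is $a_nc^n_\eps$. Let $Y_m$ be the sum of the weights of $w_2,\dots,w_{m+1}$. By Proposition \ref{erase} (2) and \eqref{Zdisc}, we may assume that the ancestral line occupies $w_1,\dots,w_{M_1}$, so that
\[H_I=M_1-1,\qquad Z^\eps_{I/n}(X^n)=Y_{H_I}.\]
The slots are sampled without replacement, hence $\e Y_m=ma_nc^n_\eps/(n-1)$ and $\Var Y_m\le\eps\,\e Y_m$. By \eqref{cn}, $Y_{\fl{tb_n}}/c_\eps$ has mean $t+o(1)$ and variance at most $t\eps/c_\eps+o(1)$. Since $\eps/c_\eps\to0$ and $Y$ is nondecreasing, for all $K,\eta>0$,
\begin{equation}\label{lln}
\lim_{\eps\to0}\limsup_n\p\Big(\sup_{t\le K}|Y_{\fl{tb_n}}/c_\eps-t|>\eta\Big)=0.
\end{equation}
Moreover $\Gamma/b_n$ is tight, by Theorem \ref{height} and (H2). This proves (1).

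For (2), fix a small $\eps$. By \eqref{lln}, outside an event of small probability, each path of $\ell$ edges in the line has weight at least $\delta c_\eps/2$. It then carries at least $\delta c_\eps a_n/2$ subtrees on its right. These subtrees are visited consecutively in lexicographical order, and meanwhile $S$ decreases by their number. By Lemma \ref{walk}, $X^n$ converges to a process with no negative jumps. So the probability that $X^n$ decreases by $\delta c_\eps/2$ over some interval of length at most $\eta$ tends to $0$, as $n\to\infty$ and then $\eta\to0$. This settles the right side. The left side follows because the law of the labelled forest is invariant under reflection.
\end{proof}

\noindent{\it Reduction to deterministic degrees.} Assume (H2). From any subsequence we may extract another one along which the variables $a_nq_{\hat\mu_n}(\fl{b_n/l})$, $l\ge1$, converge jointly in law, together with $(k_n/a_n,\kappa_n)$ if (H1) holds. By Skorokhod's representation, we may realize the degree sequences so that this convergence is almost sure. Almost every realization is then a deterministic sequence satisfying the same hypotheses. Convergence in law, and the tightness criterion based on the uniform modulus of continuity, pass from conditional to unconditional laws by Fatou's lemma and dominated convergence. It is therefore enough to prove the sufficiency parts of Theorems \ref{tight} and \ref{main} for deterministic degrees.

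\begin{proof}[Proof of Theorem \ref{tight}]
Assume (H2), with deterministic degrees. Passing to a subsequence, we may suppose that either $(k_n+\sigma_n)/a_n\to\infty$ or (H1) holds.

In the first case, $\Phi(\ell)\to\infty$ by \eqref{phisigma}. So $\p(M_1\ge\ell)=\p(D(\ell)\le1)\to0$ by \eqref{cheb}. For fixed $p$, all the leaves in $P$ thus have height less than $\ell$ with probability tending to $1$. By Lemma \ref{leaf}, $\p(\max H>3\ell)\to0$. Since $\delta$ is arbitrary, $\|\bar H^n\|_\infty\to0$ in probability.

In the second case, choose $p$ large and then $\eta$ small. By Lemmas \ref{leaf} and \ref{spine}, for large $n$ and with probability close to $1$, the event $\mathcal E_p$ fails and $\mathcal A_\eta$ holds for each leaf in $P$. We claim that then
\begin{equation}\label{modulus}
|H_i-H_j|\le3\ell\qquad\text{whenever }0\le i<j\le n\text{ and }j-i\le\eta n.
\end{equation}
Add an isolated last root $u(n)$, and give all the roots a common parent. Let $v$ be the last common ancestor of $u(i)$ and $u(j)$. Suppose that $u(j)$ is at distance more than $3\ell$ from $v$. Let $u_0,\dots,u_\ell$ be the first vertices after $v$ on the path to $u(j)$. Since $\mathcal E_p$ fails, $u_\ell\in\F_n^P$, so this path carries more than $\eta n$ vertices on its left. All of them lie strictly between $u(i)$ and $u(j)$ in lexicographical order, which is impossible. The same argument, with the right side, applies to $u(i)$. So both vertices are within distance $3\ell$ of $v$, which proves \eqref{modulus}.

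As $H_0=0$, the sequence $(\bar H^n)$ is tight with continuous limit points in both cases. Since $\max H/n\to0$ in probability, \eqref{ch} gives $\|\bar H^n-C^n\|_\infty\to0$. So (1) implies (2) and (3), and (3) implies (4) by \cite[Lemma 2.3]{DL2}.

Conversely, assume (2) or (4), the degrees being possibly random. Then $\Gamma/b_n$ is tight. Let $L$ be the number of vertices whose subtree has height exactly $\ell$. These subtrees are disjoint. They provide $L$ disjoint intervals on which $H$ increases by $\ell$, and $L$ points of $\mathcal T^n$ at mutual distances at least $2\ell/b_n$. The number of such intervals is bounded on compact subsets of $\mathbb D$, and the number of such points is bounded on compact sets of trees. Hence $L$ is tight. Every vertex counted by $N_\ell(\F_n)$ lies on the ancestral line of one of these $L$ vertices, so $N_\ell(\F_n)\le L\Gamma$. Lemma \ref{T} gives (H2).
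\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Necessity follows from Lemma \ref{walk} and Theorem \ref{tight}. For sufficiency we may take deterministic degrees. Proposition \ref{grey} gives the assertions about \eqref{cond}. By Lemma \ref{walk} and Theorem \ref{tight}, the triple is tight, and its limit points have the form $(X^{br},\bar H,\bar H)$ with $\bar H$ continuous.

Let $I$ be as in Lemma \ref{spine}. Given the unlabelled forest, $u(I)$ is a uniform leaf. The number of leaves is $k_n+\sum(d_i-1)^+\ge\sigma_n/\sqrt2$, which tends to infinity since $\kappa\ne0$. The negative steps of $B^n$ occur at a uniform subset of $\{1/n,\dots,1\}$ of this size. Their empirical distribution therefore converges in probability to the Lebesgue measure, and this remains true after any shift. So along a convergent subsequence,
\[(X^n,\bar H^n,I/n)\Longrightarrow(X^{br},\bar H,U),\]
where $U$ is uniform and independent of $(X^{br},\bar H)$. Almost surely $X^{br}$ is continuous at $U$. Lemma \ref{spine} (1) and the continuity of $Z^\eps$ then show that $Z^\eps_U(X^{br})/c_\eps\to\bar H_U$ in probability. This is \eqref{Hdef}. It determines the continuous process $\bar H$ as a function of $X^{br}$, so the limit point is unique.
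\end{proof}

\begin{proof}[Proof of Theorem \ref{gw}]
Part (1) follows from Lemma \ref{T}. Under the hypotheses of (2), condition (M) is immediate from (L). For $t<1$ and $m=\fl{nt}$, the law of the first $m$ steps of the bridge has density
\[\p(W_{n-m}=-k_n-x)/\p(W_n=-k_n),\qquad\text{evaluated at }x=W_m,\]
with respect to the law of the walk. By (L), $B^n$ converges on $[0,t]$ to the bridge $B$ of $X$ from $0$ to $-s$, whose law there has density $p_{1-t}(-s-X_t)/p_1(-s)$. Invariance under time reversal gives tightness near $1$. So $B^n\Rightarrow B$ and (H1) holds. The equivalence now follows from (1) and Theorem \ref{main}.

For $s=0$, $X^{br}$ is the normalized excursion by definition. For $s>0$, recall that $W$ first hits $-k$ at time $n$ with probability $\frac kn\p(W_n=-k)$. The density of $(S_i)_{i\le m}$ is therefore the previous one multiplied by
\[\ind_{\{\min_{[0,m]}W>-k_n\}}\frac{n(k_n+W_m)}{k_n(n-m)}.\]
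As in \cite{CP}, we pass to the limit against test functionals which vanish when the endpoint is large. We find that $X^{br}$ has density
\[\ind_{\{\inf_{[0,t]}X>-s\}}\frac{s+X_t}{s(1-t)}\frac{p_{1-t}(-s-X_t)}{p_1(-s)}\]
on $[0,t]$. This is the definition of the first passage bridge of $X$.

It remains to prove \eqref{LL}. Let $2\beta$ be the Gaussian variance of $X$, $\pi$ its L\'evy measure, and $\overline X$ its running supremum. We use two facts from \cite[Section 1.1]{DL}. First, $\eps^{-1}\int_0^t\ind_{\{\overline X_u-X_u<\eps\}}du$ converges in probability to a continuous local time $\Lambda_t$ of $\overline X-X$ at $0$. Second, the associated ladder height process is a possibly killed subordinator with drift $\beta$ and L\'evy measure $\pi((y,\infty))\,dy$.

Put $\bar c_\eps=\beta+\int\chi_\eps\,d\pi$. Since $X$ has infinite variation, $\bar c_\eps/\eps\to\infty$. Replace each jump $y$ of the unkilled subordinator by $y\wedge\eps$. Its value at time $l$ then has mean $l\bar c_\eps$ and variance at most $l\eps\bar c_\eps$. By monotonicity, both processes
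\begin{equation}\label{both}
\frac1{\bar c_\eps}\Big(\overline X_t-\sum_{u\le t}(\Delta\overline X_u-\eps)^+\Big)\qquad\text{and}\qquad\frac1\eps\int_0^t\ind_{\{\overline X_u-X_u<\eps\}}\,du
\end{equation}
converge to $\Lambda_t$ in probability, locally uniformly in $t$. By absolute continuity, their difference still tends to $0$, uniformly on compact subsets of $[0,1)$, when $X$ is replaced by $B$.

Let $U$ be an independent uniform time. The path $(X^{br}_U-X^{br}_{(U-u)-},\,0\le u\le U)$ is the beginning of the time reversal of the shift of $X^{br}$ at $U$, and this reversed process has the law of $B$. For this process and $t=U$, the two expressions in \eqref{both} are $Z^\eps_U(X^{br})/\bar c_\eps$ and the expression in \eqref{LL}. So it suffices to show that $c_\eps/\bar c_\eps\to1$ in probability.

We have $c_\eps=\beta+\sum_{u\le1}\chi_\eps(\Delta B_u)$. In $\sum_{u\le1/2}\chi_\eps(\Delta X_u)$, the jumps larger than $1$ contribute $O(\eps)$, both a.s.\ and in mean. The other jumps have a sum of variance at most $\eps\bar c_\eps$. Hence $(\beta/2+\sum_{u\le1/2}\chi_\eps(\Delta X_u))/\bar c_\eps\to1/2$ in probability. By absolute continuity the same holds for each half of $B$, which ends the proof.
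\end{proof}

\noindent{\bf Remarks}: 1. \emph{The condition of {\rm\cite{BR}} is not necessary.} It requires that
\[\lim_{y\to\infty}\limsup_n\int_y^{\sigma_n}\frac{d\lambda}{\psi^n(\lambda)}=0,\qquad\text{where }\ \psi^n(\lambda)=\lambda\sum_i\frac{d_i-1}{\sigma_n}(1-e^{-\lambda d_i/\sigma_n}).\]
Take a tree with $r$ vertices of degree $m=2^r$, all the others being leaves. Then $n=rm+1$, and we let $b_n=\sqrt r\to\infty$. Condition (H1) holds with $(s,\kappa)=(0,\delta_0)$. We have $x_1=r$, and \eqref{phi} gives $\Phi(x)\ge x^2/(36r)$ for $x\le r$. Thus $x_j\le36r/j$, (H2) holds, and the limit is the Brownian tree. However $\psi^n(\lambda)\le\lambda n/\sigma_n$, so the integral is at least $(\sigma_n/n)\log(\sigma_n/y)$, which tends to infinity.

\medskip\noindent 2. \emph{The local hypothesis cannot be removed from Theorem $\ref{gw}$.} Keep $m=2^r$ and $b_n=\sqrt r$, but take $n=(r+1)m$, $k_n=1$ and
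\[\mu_n=(1-\eta_n)\big((1-\tfrac1m)\delta_0+\tfrac1m\delta_m\big)+\eta_n\delta_1.\]
Let $\eta_n>0$ tend to $0$ fast enough. The rescaled walk $W$ converges to Brownian motion, and the computation above gives \eqref{DL}. In the conditioned tree, the number of vertices of degree $1$ is congruent to $-1$ modulo $m$, and it equals $m-1$ with probability tending to $1$. So (H1) holds with $(s,\kappa)=(0,\delta_0)$. On this event, however,
\[a_nq_{\hat\mu_n}(\fl{b_n})\ge a_n\hat\mu_n(1)^{b_n}\ge2^r(2r+2)^{-\sqrt r}\longrightarrow\infty.\]
By Theorem \ref{tight}, the conditioned height process is not tight.

\medskip\noindent 3. \emph{Forests with many trees.} Take deterministic degrees with $k_n/(1+\sigma_n)\to\infty$, which corresponds to $s=\infty$. If $(\bar H^n)$ is tight for some scales, then $k_n/a_n\to\infty$. Otherwise (H1) would hold along a subsequence with $\kappa=0$, contrary to Proposition \ref{grey}. The proof of Theorem \ref{tight} then shows that the only possible limit of $\bar H^n$ is $0$.

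If moreover $k_n\le n/4$, the height is given by Theorem \ref{height} (2). Indeed, \eqref{phisigma} gives $G(x)\ge xe^{-4k_n/n}$ for $x\le n\wedge(nk_n/\sigma_n^2)$. Iterating up to the index which realizes $h$, we see that $z=hk_n/n$ satisfies $ze^{4z}\ge k_n\wedge(k_n/\sigma_n)^2$. Hence $\Phi(h)\ge z\to\infty$, and $\Gamma/h\to1$ in probability.

\end{document}
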